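\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\oG}{\overline{G}}

\title{The congruence subgroup property for division algebras of odd degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

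\begin{document}
\maketitle

\begin{abstract}
We prove Serre's congruence subgroup conjecture for the norm one group of every central
division algebra of odd degree over every number field. More generally, we prove it for all
division algebras of degree at least three that split at the real places. The result is
unconditional and needs no assumption on the size of the rank. It follows that the profinite
completions of the corresponding uniform lattices have finite conjugacy width, as predicted by
a conjecture of Avni and Meiri.

The proof confronts a non-central congruence kernel with the units in the centralizer of a
random element. Its main tools are Hecke operators and the large sieve.
\end{abstract}

\section{Introduction}

\subsection{Main Result}

Let $\bG$ be a simply connected, absolutely almost simple group over a number field $K$. Let
$S$ be a finite set of places that contains the archimedean ones and contains no finite place
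at which $\bG$ is anisotropic. The congruence kernel $C^S(\bG)$ is the kernel of the map from
the profinite completion of an $S$-arithmetic subgroup to its congruence completion. The
Congruence Subgroup Property (CSP) is the assertion that this kernel is finite. Serre
\cite{Ser70} conjectured that CSP holds whenever the $S$-rank of $\bG$ is at least two.

Much is known about this conjecture; see the survey \cite{PR10}. For example:
\begin{itemize}
\item It holds for isotropic groups, by work that begins with \cite{BMS67,Ser70} and
culminates in \cite{Rag76,Rag86}.
\item It holds for many anisotropic groups, among them spin groups in at least five variables,
by work of Kneser, Rapinchuk and Tomanov. These proofs rely on a good supply of semisimple
$K$-subgroups.
\item Prasad and Rapinchuk \cite{PR96} computed the metaplectic kernel. This reduces the
conjecture to the centrality of $C^S(\bG)$.
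\item For the norm one group $\SL_1(D)$ of a division algebra, the available results concern
infinite sets $S$ \cite{PR96,PR16}. The strongest is a recent theorem of Rapinchuk
\cite{Rap26}, in which $S$ has positive Dirichlet density.
\end{itemize}
The group $\SL_1(D)$ has no unipotent elements, and if $D$ has prime degree then its only
proper connected $K$-subgroups are tori. Its arithmetic subgroups are not boundedly generated
\cite{CRRZ22}, so the approach to CSP through bounded generation \cite{PlRa93,Lub95} is not
available either.

Avni and Meiri \cite{AM23} proposed to use conjugacy width in place of bounded generation. A
group has finite conjugacy width if, for each element $g$, there is a bound on the number of
conjugates of $g^{\pm1}$ needed to write the elements of the normal closure of $g$. They
conjectured a quantitative form of this property for higher rank arithmetic groups, showed
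that it implies CSP, and singled out $\SL_1(D)$ as the principal case in which CSP is unknown.
We prove:

\begin{theorem}\label{thm:main}
Let $D$ be a central division algebra of degree $d\geq3$ over a number field $K$, and assume
that $D$ splits at every real place of $K$. Let $S$ be a finite set of places that contains the
archimedean ones and contains no finite place $v$ for which $D\otimes K_v$ is a division
algebra. Then $C^S(\SL_1(D))$ is finite and central.

It is trivial unless $K$ is totally imaginary and $S$ consists of the archimedean places. In
that case it is isomorphic to a subgroup of the group of roots of unity in $K$.
\end{theorem}

The assumption on real places is automatic if $d$ is odd or $K$ is totally imaginary. Hence:

\begin{corollary}
Serre's conjecture holds for $\SL_1(D)$, for every $S$, whenever $D$ is a central division
algebra of odd degree $d\geq3$ over a number field.
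\end{corollary}

\begin{remark}
We do not prove the conjecture of Avni and Meiri itself, only the consequence stated in
Corollary \ref{cor:width}. Nor do we treat quaternion algebras, algebras ramified at a real
place, or unitary groups.
\end{remark}

\subsection{Applications}

In this subsection $\Gamma$ is an $S$-congruence subgroup of a group as in Theorem
\ref{thm:main}. Examples include uniform lattices in $\SL_d(\mathbb R)$ and in
$\SL_d(\mathbb C)$, for every $d\geq3$.

\subsubsection{Conjugacy width}

By \cite[\S1.1]{AM23}, CSP for $\Gamma$ is equivalent to finite conjugacy width of its
profinite completion. Therefore:

\begin{corollary}\label{cor:width}
The profinite completion of $\Gamma$ has finite conjugacy width.
\end{corollary}

\subsubsection{Representation growth}

Lubotzky and Martin \cite{LM04} showed that CSP implies polynomial representation growth.
Therefore:

\begin{corollary}
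The number of irreducible complex representations of $\Gamma$ of dimension at most $N$ is
bounded by a polynomial in $N$.
\end{corollary}

\subsection{Sketch of the proof}

Suppose that the congruence kernel is not central. As in \cite{PlRa93,Lub95}, we obtain a
finite simple group $F$ and many distinct Hecke translates of a homomorphism to $F$. For a
suitable prime $P$ with residue field $k_P$, these give a homomorphism from a finite index
subgroup of $\Gamma$ to a wreath product $F^{k_P}\rtimes\mathrm{Aff}(k_P)$.

Fix a large prime number $\ell$. Call $y\in\Gamma$ good if its eigenvalues modulo $P$ are
$\ell$th powers, while some unit $z\in O[y]$ has eigenvalues modulo $P$ that are distinct
modulo $\ell$th powers. Then $z$ permutes the cycles of $y$ on $k_P^\times$ in orbits whose
sizes are divisible by $\ell$, and it preserves their monodromy in $F$. The use of elements of
the centralizing torus goes back to the centrality criteria of Prasad and Rapinchuk
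\cite{PR16}. The proof has three steps.

\begin{enumerate}
\item There are boundedly many short elements $c$ such that, for every $w$ in a given residue
class, one of the products $cw$ is not good (\S\ref{sec:kernel}). If $F$ is non-abelian, $c$
changes the monodromy of a single cycle. It is built from nested commutators, as in
\cite{BS92}.
\item The products $cw$ form a very thin set, but their characteristic polynomials are typical
(\S\ref{sec:counting}). The reason is that a set defined by characteristic polynomials is
invariant under Hecke correspondences. This invariance is familiar from Linnik's ergodic
method; see \cite{ELMV11}.
\item For a suitable $P$, most elements of the residue class are good (\S\ref{sec:units}). The
unit $z$ comes from Dirichlet's theorem, and this is where higher rank is essential. We know
nothing about its size, but the extension generated by $z^{1/\ell}$ has small discriminant.
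This lets us apply Linnik's large sieve argument, in the form used in \cite{DK00}.
\end{enumerate}
Goodness depends only on the characteristic polynomial, so these statements contradict each
other.

There is a further difficulty in the third step. The unit $z$ has to lie in the order $O[y]$,
and we cannot rule out large prime factors of its conductor. We show that, counted with
multiplicity, there are typically at most $d-3$ of them. Each costs at most one independent
unit, and there are at least $d-1$ independent units to begin with.

\section{Notations}

We fix $K,D,d$ as in Theorem \ref{thm:main} and use the following notation:
\begin{itemize}
\item $O$ is the ring of integers of $K$ and $n=[K:\mathbb Q]$. For an ideal $I$, $|I|$ is its
norm. For a prime $P$, $K_P$, $O_P$ and $k_P$ are the completion, its valuation ring and the
residue field.
\item $\mathfrak D$ is a maximal order of $D$, $\bG=\SL_1(D)$ and
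$\Gamma=\bG(K)\cap\mathfrak D$. The principal congruence subgroup of level $I$ is $\Gamma[I]$.
If $D$ splits at $P$, we identify $\mathfrak D\otimes O_P$ with $\Mat_d(O_P)$.
\item $G=\bG(K\otimes\mathbb R)=\prod_{v|\infty}\SL_d(K_v)$. The group $\Gamma$ is an
irreducible uniform lattice in $G$, and both groups have Property (T). Haar measure is
normalized by $\vol(\Gamma\backslash G)=1$. For a matrix $g$ over $K\otimes\mathbb R$, $\|g\|$
is the largest operator norm of a component.
\item For $y\in\Gamma$, $f_y=t^d-e_1(y)t^{d-1}+\dots+(-1)^d$ is the reduced characteristic
polynomial. The coefficients $e_j$ are also regarded as functions on $G$.
\item $\hG$ and $\oG$ are the arithmetic and congruence completions of $\bG(K)$ with respect
to $\Gamma$. Thus $\oG$ is the group of finite adelic points. The kernel of $\hG\to\oG$ is $C$,
and $C_0$ is the closure of $[\hG,C]$.
\end{itemize}
The group $\bG(K)$ satisfies the Margulis--Platonov conjecture, by work of Segev, Seitz and
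others; see \cite[\S3.5]{PR10}. We use the following consequences.

\begin{enumerate}
\item[(A)] $C/C_0$ is finite. If $C^S(\bG)$ is finite, then it is central and has the form
described in Theorem \ref{thm:main} \cite[\S3.6 and Theorems 2 and 3]{PR10}.
\item[(B)] Let $\mathcal Q$ be a set of primes of positive Dirichlet density at which $D$
splits. Then the congruence kernel of $\bG$ with respect to $\mathcal Q\cup\{v|\infty\}$ is
trivial \cite[Theorem 1.1]{Rap26}.
\end{enumerate}
For $S$ as in Theorem \ref{thm:main}, $C^S(\bG)$ is a quotient of $C$; see \cite{Rag76}. By
(A), it is therefore enough to prove that $C_0=1$.

\section{Non-central congruence kernels}\label{sec:kernel}

In this section we assume that $C_0\neq1$. Fix a maximal proper open normal subgroup $C_1$ of
$C_0$, and let $F=C_0/C_1$. This is a finite simple group, possibly abelian. Let $U$ be the
normalizer of $C_1$ in $\hG$, and let $\overline U$ be its image in $\oG$.

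\subsection{Free primes}

\begin{lemma}\label{lem:Theta}
There are a compact open subgroup $\Theta\subseteq U$ with $\Theta\cap C=C_0$, and a continuous
homomorphism $\rho:\Theta\to F$ extending the projection $C_0\to F$. The image of $\Theta$ in
$\oG$ can be taken to be the closure of some $\Gamma[M_0]$.
\end{lemma}

\begin{proof}
By (A), $C_1$ is open in $C$. Choose an open normal subgroup $\Theta_1$ of $\widehat\Gamma$
with $\Theta_1\cap C\subseteq C_1$. Modulo $\Theta_1\cap C$, the group $\Theta_1C_0$ is the
direct product of the images of $\Theta_1$ and $C_0$. Hence it normalizes $C_1$, and
$C_0\to F$ extends to it. Let $\Theta$ be its intersection with the preimage of the closure of
$\Gamma[M_0]$, for a sufficiently divisible $M_0$.
\end{proof}

Put $\Gamma_0=\Theta\cap\bG(K)$. This is a finite index subgroup of $\Gamma$, dense in
$\Theta$.

\begin{definition}
A prime $P\nmid M_0$ at which $D$ splits is {\bf free} if
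$\bG(K_P)\not\subseteq\overline U$.
\end{definition}

If $P$ is free then $\overline U\cap\bG(K_P)=\SL_d(O_P)$, because $\SL_d(O_P)$ is a maximal
subgroup of $\SL_d(K_P)$.

\begin{proposition}\label{prop:free}
For every prime number $\ell$, there are arbitrarily large $X$ for which at least
$X/(\log X)^2$ free primes satisfy $X<|P|\leq2X$ and $|P|\equiv1\pmod\ell$.
\end{proposition}

\begin{proof}
Otherwise the free primes with $|P|\equiv 1\pmod \ell$ have density zero. There is then a set
$\mathcal Q$ of primes of positive Dirichlet density, at which $D$ splits, such that
$\overline U$ contains the restricted product $G_{\mathcal Q}$ of the groups $\bG(K_Q)$,
$Q\in\mathcal Q$. The group $G_{\mathcal Q}$ is topologically perfect and has no proper open
subgroup of finite index.

Let $C_2$ be the intersection of the $\hG$-conjugates of $C_1$. Put $G'=\hG/C_2$ and
$C'=C/C_2$, and let $B\subseteq G'$ be the preimage of $G_{\mathcal Q}$. The stabilizer in $B$
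of any conjugate of $C_1$ maps onto $G_{\mathcal Q}$ and contains $C_0/C_2$, so it has finite
index. Hence $C'$ is an inverse limit of finite quotients on which $B$ acts. The kernel of each
of these actions maps onto $G_{\mathcal Q}$. Since $C'$ is compact, the centralizer $Z$ of $C'$
in $B$ also maps onto $G_{\mathcal Q}$, and so does the closure $Z'$ of $[Z,Z]$. Both are normal
in $G'$.

The group $G'/Z'$ is an extension of $\oG/G_{\mathcal Q}$ by the profinite group $C'Z'/Z'$, and
the image of $\bG(K)$ is dense in it. Thus $C'Z'/Z'$ is a quotient of the congruence kernel
with respect to $\mathcal Q\cup\{v|\infty\}$. By (B), $C'\subseteq Z'$.

Suppose that $g\in G'$ maps to the factor of $\oG$ complementary to $G_{\mathcal Q}$. Then
$x\mapsto[g,x]$ maps $Z$ to its central subgroup $Z\cap C'$, so it is a homomorphism and is
trivial on $Z'$. In particular, $g$ centralizes $C'$. These elements and $Z$ generate $G'$, so
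$C'$ is central. This gives $C_0\subseteq C_2\subseteq C_1$, a contradiction.
\end{proof}

\subsection{A cocycle}

Let $\nu=|C/C_0|$ and $m=2\nu$. Let $P$ be a free prime that does not divide $\nu|F|$. For a
matrix $b$ that is diagonal modulo $P$, let $\alpha(b)\in k_P^\times$ be the ratio of its first
two diagonal entries modulo $P$. Let $\Gamma_1$ be the group of elements of $\Gamma_0$ that are
diagonal modulo $P^m$. Let $M$ be an ideal prime to $P$, and put $N=\Gamma_0\cap\Gamma[MP^m]$.

\begin{lemma}\label{lem:cocycle}
There is a function $\sigma:\Gamma_1\times k_P\to F$ such that
\begin{equation}\label{eq:cocycle}
\sigma(bb',j)=\sigma(b,\alpha(b')j)\,\sigma(b',j).
\end{equation}
The resulting homomorphism $N\to F^{k_P}$ is onto if $F$ is non-abelian. If $F$ is abelian, its
image contains a translation invariant subgroup that does not consist of constant functions.
\end{lemma}

\begin{proof}
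Let $\pi$ be a uniformizer at $P$, and let $a=\diag(\pi^\nu,\pi^{-\nu},1,\dots,1)$. Choose a
lift $\tilde a\in\hG$ of $a$ that is a $\nu$th power of a lift of
$\diag(\pi,\pi^{-1},1,\dots,1)$.

We claim that $\tilde a^{-1}x\tilde a\in\Theta$ for every $x\in\Theta$ whose $P$-component lies
in $J=\SL_d(O_P)\cap a\SL_d(O_P)a^{-1}$. Indeed, $\tilde a^{-1}x\tilde a$ lies in $\Theta C$,
and $\Theta C/C_0=\Theta/C_0\times C/C_0$. Projecting to $C/C_0$ gives a continuous homomorphism
in $x$, which is trivial on $C_0$. It is trivial if the $P$-component of $x$ is diagonal,
because it is then the $\nu$th power of a commutator in the central extension $\hG/C_0$. It is
trivial on the root subgroups of $J$, because $P\nmid\nu$. These elements generate, which
proves the claim.

For $j\in k_P$ choose a representative in $O_P$ and a lift $u_j\in\Theta$ of the elementary
matrix $e_{1,2}(j\pi^{m-1})\in\SL_d(O_P)$. Put $g_j=u_j\tilde a$. The images of the $g_j$ lie in
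distinct left cosets of $\SL_d(O_P)$ in $\bG(K_P)$.

Let $B\subseteq\Theta$ consist of the elements whose $P$-component is, modulo $P^m$, a product
of a diagonal matrix and a matrix $e_{1,2}(x\pi^{m-1})$ with $x\in O_P$. The group $B$ permutes
these cosets, and so it acts on $k_P$. The action is by affine maps and includes all
translations. An element $b\in\Gamma_1$ acts by multiplication by $\alpha(b)$. By the claim, we
can define
\[
\sigma(b,j)=\rho\big(g_{b\cdot j}^{-1}\,b\,g_j\big)\qquad(b\in B).
\]
This is a cocycle, which proves \eqref{eq:cocycle}.

The closure of $N$ contains $C_0$. On $C_0$, the map $\sigma(\cdot,j)$ is a surjection with
kernel $g_jC_1g_j^{-1}$. These kernels are distinct, because $P$ is free. If $F$ is non-abelian,
it follows that $C_0$ maps onto $F^{k_P}$. If $F$ is abelian, the image of $C_0$ contains a
non-constant function. It is translation invariant because $B$ normalizes $C_0$.
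\end{proof}

\subsection{Good elements}

The next definition does not use the assumption $C_0\neq1$.

\begin{definition}\label{def:good}
Let $\ell$ be a prime number, and let $P$ be a prime at which $D$ splits, with
$|P|\equiv1\pmod\ell$.
\begin{enumerate}
\item An element of $\Gamma$, or of $\SL_d(O/P^k)$, is {\bf $P$-admissible} if its eigenvalues
modulo $P$ are distinct and are $\ell$th powers in $k_P^\times$.
\item A $P$-admissible $y\in\Gamma$ is {\bf $P$-good} if there is $z\in O[y]\cap\Gamma$ whose
eigenvalues modulo $P$ lie in $d$ distinct classes of $k_P^\times/(k_P^\times)^\ell$.
\end{enumerate}
\end{definition}

Both properties depend only on $f_y$.

\begin{proposition}\label{prop:patterns}
Fix an ideal $M$ and a prime number $\ell>|F|\cdot[\Gamma:\Gamma_0]$. Let $P$ be a free prime of
sufficiently large norm with $|P|\equiv1\pmod\ell$, and let $\bar y\in\SL_d(O/P^m)$ be
$P$-admissible. There is a set $\mathcal S\subseteq\Gamma_0\cap\Gamma[MP^m]$ such that:
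\begin{enumerate}
\item $|\mathcal S|\leq|F|$, and $\log\|c\|=O\big((\log|P|)^3\big)$ for every
$c\in\mathcal S$.
\item For every $w\in\Gamma_0$ that reduces to $\bar y$, there is $c\in\mathcal S$ such that
$cw$ is not $P$-good.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose the identification $\mathfrak D\otimes O_P\cong\Mat_d(O_P)$ so that $\bar y$ is diagonal,
and let $\sigma$ be as in Lemma \ref{lem:cocycle}. Suppose that $y\in\Gamma_0$ reduces to
$\bar y$ and is $P$-good. Replace the element $z$ of Definition \ref{def:good} by a power that
lies in $\Gamma_0$, with a positive exponent smaller than $\ell$. As $z$ is a polynomial in $y$,
we get
\begin{equation}\label{eq:z}
z\in\Gamma_1,\qquad zy=yz,\qquad\alpha(y)\in(k_P^\times)^\ell,\qquad
\alpha(z)\notin(k_P^\times)^\ell .
\end{equation}

Fix a finite generating set of $\Gamma_0$. By Property (T), the lazy random walk on the cosets
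of a subgroup of index $|P|^{O(1)}$ is within a factor of two of the uniform distribution after
$O(\log|P|)$ steps. In particular, $N$ is generated by elements of word length $O(\log|P|)$.
\smallskip

\noindent{\bf Case 1:} $F$ is abelian. Identify $F$ with a prime field $\mathbb F$, and let
$\chi:k_P^\times\to\overline{\mathbb F}^\times$ be a character of order $\ell$. For
$b\in\Gamma_1$ put
\[
\phi(b)=\sum_{j\neq0}\chi(j)\sigma(b,j).
\]
By \eqref{eq:cocycle}, $\phi(bb')=\chi(\alpha(b'))^{-1}\phi(b)+\phi(b')$. Comparing $\phi(yz)$
with $\phi(zy)$ in \eqref{eq:z}, we see that $\phi(y)=0$ for every $P$-good $y\in\Gamma_0$ that
reduces to $\bar y$.

By Lemma \ref{lem:cocycle}, the $\overline{\mathbb F}$-span of the image of $N$ contains a
non-trivial additive character of $k_P$. The Gauss sum of this character with $\chi$ is
non-zero, since $|P|\neq0$ in $\mathbb F$. Hence some generator $c$ of $N$, of length
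$O(\log|P|)$, has $\phi(c)\neq0$. As $\phi(cw)=\phi(c)+\phi(w)$, we can take
$\mathcal S=\{1,c\}$.
\smallskip

\noindent{\bf Case 2:} $F$ is non-abelian. We first construct, for every $f\in F$, an element
$c_f\in N$ of length $O((\log|P|)^3)$ with $\sigma(c_f,1)=f$ and $\sigma(c_f,j)=1$ for all
$j\neq1$.

Run the random walk for $O(\log|P|)$ steps and condition it to end in $N$. For each $j\neq1$,
the endpoint $x$ satisfies $\sigma(x,1)\neq1$ and $\sigma(x,j)=1$ with probability bounded away
from zero. Taking independent samples, we find $O(\log|P|)$ elements of $N$, each of length
$O(\log|P|)$ and non-trivial at $1$, such that every $j\neq1$ is a coordinate at which one of
them is trivial.

If $x,x'\in N$ are non-trivial at $1$, then so is $[x,gx'g^{-1}]$ for some $g\in N$ of length
$O(\log|P|)$, because $F$ is simple and non-abelian. This commutator is trivial wherever $x$ or
$x'$ is. Combine our elements in this way along a binary tree of depth
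$\log_2\log|P|+O(1)$. Each level multiplies the length by $4$ and adds $O(\log|P|)$. The result
has length $O((\log|P|)^3)$ and is non-trivial exactly at $1$. Products of boundedly many short
conjugates of it give all the elements $c_f$.

Let $o$ be the order of $\alpha(\bar y)$. For $y\in\Gamma_0$ that reduces to $\bar y$, put
\[
Z(y)=\{j\in k_P^\times\mid\sigma(y^o,j)=1\}.
\]
By \eqref{eq:cocycle}, $Z(y)$ is invariant under $\alpha(b)$ for every $b\in\Gamma_1$ that
commutes with $y$. In particular, it is a union of cosets of $\langle\alpha(\bar y)\rangle$. If
$y$ is $P$-good, then \eqref{eq:z} shows that the number of these cosets is divisible by
$\ell$.

Now let $y=c_fw$. Then $\sigma(y^o,1)=f\sigma(w^o,1)$, while $\sigma(y^o,j)=\sigma(w^o,j)$ for
$j\notin\langle\alpha(\bar y)\rangle$. As $f$ varies, the number of cosets in $Z(c_fw)$
therefore takes two consecutive values. They cannot both be divisible by $\ell$, so we can take
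$\mathcal S=\{c_f\mid f\in F\}$.
\end{proof}

\section{Counting by characteristic polynomials}\label{sec:counting}

\subsection{Test functions}

Fix real numbers $1=\lambda_1>\lambda_2>\dots>\lambda_d$ with sum zero. Put
$\omega_j=\lambda_1+\dots+\lambda_j$ and $\omega=\omega_1+\dots+\omega_{d-1}$. By taking
$\lambda_2,\dots,\lambda_d$ close to $-1/(d-1)$, we arrange that
\[
d/2\leq\omega\leq d/2+0.01.
\]
In what follows $R$ tends to infinity, and
\[
Y=e^{nR},\qquad H=R^{4/5}.
\]
The letter $\kappa$ denotes a positive constant that may decrease from line to line.

\begin{definition}
A function $h:G\to[0,\infty)$, depending on $R$, is a {\bf test function} if $\int h\leq1$ and:
\begin{enumerate}
\item On the support of $h$, the singular values of every component are $e^{R\lambda_i+O(H)}$.
\item Both $h$ and its Lipschitz constants with respect to small left and right translations
are bounded by $Y^{-2\omega}e^{O(H)}$.
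\end{enumerate}
\end{definition}

The region described in the first condition, and a unit neighborhood of it, have measure
$Y^{2\omega}e^{O(H)}$. Hence $x^{-1}\Gamma x$ has at most $Y^{2\omega}e^{O(H)}$ points there,
uniformly in $x\in G$. The following is the usual deduction of counting from mixing; compare
\cite{GN12}.

\begin{lemma}\label{lem:count}
Let $h$ be a test function. For every finite index subgroup $\Lambda\subseteq\Gamma$, every
$\gamma\in\Gamma$ and every $x\in G$,
\[
[\Gamma:\Lambda]\sum_{y\in\gamma\Lambda}h(x^{-1}yx)=\int h+
O\big([\Gamma:\Lambda]e^{-\kappa R}\big).
\]
\end{lemma}

\begin{proof}
Let $\beta$ be a smooth probability density supported in the ball of radius $\eta$ about $1$.
Replacing $h$ by its two-sided convolution with $\beta$ changes the sum over $y$ by at most
$\eta e^{O(H)}$. The smoothed sum is the integral of $h$ against a matrix coefficient of
$L^2(\Lambda\backslash G)$, formed from the periodizations of two translates of $\beta$.

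The constant functions contribute $\int h/[\Gamma:\Lambda]$. Their orthogonal complement has no
vector fixed by a simple factor of $G$, and every factor has rank at least two. By the uniform
decay of matrix coefficients \cite{Oh02}, the rest of the coefficient at $g$ is
$O(\eta^{-O(1)}\|g\|^{-\kappa})$, independently of $\Lambda$. Take $\eta$ to be a small power of
$e^{-R}$.
\end{proof}

For a coset $\mathcal C$ of $\Lambda$ and a subset $\mathcal N\subseteq\mathcal C$, write
\[
\mu_h^{\mathcal C}(\mathcal N)=[\Gamma:\Lambda]\sum_{y\in\mathcal N}h(y).
\]

\subsection{Stable sets}

\begin{definition}
A subset $\mathcal N$ of a coset $\mathcal C$ is {\bf stable} if membership of $y\in\mathcal C$
in $\mathcal N$ depends only on $f_y$.
\end{definition}

Denote the centralizers of $y$ in $G$ and in $\Lambda$ by $G_y$ and $\Lambda_y$, and put
$\Orb_y(h)=\int_{G_y\backslash G}h(g^{-1}yg)\,dg$.

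\begin{proposition}\label{prop:stable}
Let $\Lambda=\Gamma[I]$, where $\log|I|=O(H)$. Let $\mathcal C$ be a coset of $\Lambda$ and let
$\mathcal N\subseteq\mathcal C$ be stable. For every test function $h$,
\[
\mu_h^{\mathcal C}(\mathcal N)=\sum_{[y]\subseteq\mathcal N}\vol(\Lambda_y\backslash G_y)
\Orb_y(h)+O(e^{-\kappa R}),
\]
where the sum is over $\Lambda$-conjugacy classes. The error term is uniform in $\mathcal N$.
\end{proposition}

\begin{proof}
Define a function on $\Lambda\backslash G$ by
\[
\Phi(x)=[\Gamma:\Lambda]\sum_{y\in\mathcal N}h(x^{-1}yx).
\]
The left hand side of the proposition is $\Phi(1)$. By unfolding, the sum on the right is the
mean $\overline\Phi$ of $\Phi$. By Lemma \ref{lem:count}, $\Phi$ is bounded. Its Lipschitz
constant and the volume of $\Lambda\backslash G$ are both $e^{O(H)}$. It is therefore enough to
prove that $\|\Phi-\overline\Phi\|_2=O(e^{-\kappa R})$, the norm being taken with respect to
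the invariant probability measure.

Let $T=e^{\kappa_0R}$, where $\kappa_0>0$ is small, and let $\mathcal Q$ be the set of primes
with $T<|Q|\leq2T$. These do not divide $I$, and $D$ splits at them. For $Q\in\mathcal Q$, let
$\mathcal H_Q$ be the set of $g\in\bG(K)$ that lie in the closure of $\Lambda$ at all primes
other than $Q$, and in
\[
\SL_d(O_Q)\diag(\pi_Q,1,\dots,1,\pi_Q^{-1})\SL_d(O_Q)
\]
at $Q$. This set is closed under inversion. By strong approximation, $g\mapsto gO_Q^d$
identifies $\mathcal H_Q/\Lambda$ with one orbit of $\SL_d(O_Q)$ on lattices. Let $n_Q$ be its
size.

Let $1_{Q,g}(y)$ be $1$ if $y$ preserves $gO_Q^d$ and $Q\nmid\disc f_y$, and $0$ otherwise. It
depends only on $y$ modulo $Q^2$. We note two facts.
\begin{enumerate}
\item $\sum_{g\in\mathcal H_Q/\Lambda}1_{Q,g}(y)\leq d^2$. Indeed, if $Q\nmid\disc f_y$ then
$O_Q[y]$ is a product of unramified valuation rings. A $y$-invariant lattice is obtained from
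$O_Q^d$ by scaling its components, and there are at most $d^2$ ways to get the required
elementary divisors.
\item The Haar mean of $n_Q1_{Q,g}$ on $\SL_d(O_Q)$ is $1+O(1/|Q|)$. Indeed, the stabilizer of
$gO_Q^d$ has index $n_Q$, and its image modulo $Q$ is a parabolic subgroup. In such a subgroup
the proportion of elements with a repeated eigenvalue is $O(1/|Q|)$.
\end{enumerate}
Put
\[
\Phi_Q(x,g)=n_Q[\Gamma:\Lambda]\sum_{y\in\mathcal N}1_{Q,g}(y)\,h(x^{-1}yx).
\]
If $y\in\mathcal C$ and $1_{Q,g}(y)=1$, then $g^{-1}yg\in\mathcal C$. Since $\mathcal N$ is
stable, we get
\begin{equation}\label{eq:symmetry}
\Phi_Q(x,g)=\Phi_Q(g^{-1}x,g^{-1}).
\end{equation}

We claim that, for every $x$,
\begin{equation}\label{eq:bessel}
\avg_{Q\in\mathcal Q}\ \avg_{g\in\mathcal H_Q/\Lambda}\big|\Phi_Q(x,g)-\Phi(x)\big|=O(T^{-1/3}).
\end{equation}
For suitable signs $\epsilon_{Q,g}$, the left hand side equals
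\[
[\Gamma:\Lambda]\sum_{y\in\mathcal N}h(x^{-1}yx)\avg_Q\xi_Q(y),\qquad\text{where}\quad
\xi_Q(y)=\avg_g\epsilon_{Q,g}\big(n_Q1_{Q,g}(y)-1\big).
\]
Apply the Cauchy--Schwarz inequality and then extend the sum from $\mathcal N$ to $\mathcal C$.
By the two facts above, $\xi_Q$ is bounded and has Haar mean $O(1/T)$. For $Q\neq Q'$, apply
Lemma \ref{lem:count} to the cosets of $\Gamma[IQ^2Q'^2]$. It shows that the weighted sum of
$\xi_Q\xi_{Q'}$ over $\mathcal C$ is $O(T^{-2}+T^{O(1)}e^{-\kappa R})$. The diagonal terms
contribute $O(1/|\mathcal Q|)$. If $\kappa_0$ is small enough, this proves \eqref{eq:bessel}.

Let $\mathcal T\Phi(x)=\avg_Q\avg_g\Phi(g^{-1}x)$. The map $(x,g)\mapsto(g^{-1}x,g^{-1})$
preserves the invariant measure on the Hecke correspondence. Thus \eqref{eq:symmetry} and
\eqref{eq:bessel} give $\|\Phi-\mathcal T\Phi\|_1=O(T^{-1/3})$. Since $\Phi$ is bounded,
$\|\Phi-\mathcal T\Phi\|_2=O(T^{-1/6})$. By \cite[Theorem 1.1]{COU01}, the norm of each Hecke
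operator in $\mathcal T$ on functions of mean zero tends to $0$ as $|Q|\to\infty$, uniformly in
the level. Hence $\|\Phi-\overline\Phi\|_2=O(T^{-1/6})$, as required.
\end{proof}

\subsection{Multiplying by a short element}

We define two test functions $h_1,h_2$ as the densities of random products $u^-su^+$. The
factors are independent. The matrices $u^-$ and $u^+$ are lower and upper unipotent, with fixed
smooth densities supported close to the identity. The matrix $s=\diag(s_1,\dots,s_d)\in G$ is
specified by the coordinates
\[
s^{(j)}=s_1\cdots s_j\in(K\otimes\mathbb R)^\times,\qquad 1\leq j\leq d-1.
\]
Their signs or arguments are uniformly distributed, and the numbers
$(\log|s^{(j)}_v|-R\omega_j)/H$ are independent with a fixed smooth density. For $h_1$ this
density is supported in $[-1,1]$. For $h_2$ it is supported in $[-5,5]$ and is positive on
$[-4,4]$.

In these coordinates Haar measure is $du^-\,ds\,du^+$ times a character of $s$, whose value is
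$Y^{2\omega}e^{O(H)}$. Since $s$ is dominant, a small left or right translation changes the
coordinates by a comparably small amount. So $h_1$ and $h_2$ are indeed test functions, each of
integral $1$.

\begin{proposition}\label{prop:domination}
There is a constant $A$, depending only on $D$, with the following property. Let
$\Lambda,\mathcal C,\mathcal N$ be as in Proposition \ref{prop:stable}, and let $c\in\Lambda$
satisfy $\log\|c\|=O(R^{3/4})$. Then
\[
\mu_{h_1}^{\mathcal C}\big(\{w\in\mathcal C\mid cw\in\mathcal N\}\big)\leq
A\,\mu_{h_2}^{\mathcal C}(\mathcal N)+o(1).
\]
\end{proposition}

\begin{proof}
Let $\Delta_j$ be the $j$th leading principal minor of $u^+cu^-$. At each place $v$ it is a
polynomial of bounded degree in $u^\pm$. Its coefficients are linear functions of $\wedge^jc$
that together determine this matrix, and $\|\wedge^jc_v\|\geq1$. So its largest coefficient is
bounded away from zero. It follows that the probability that $|\Delta_j|_v\leq2e^{-H}$ for some
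$j$ and $v$ tends to $0$. Also $|\Delta_j|_v\leq e^H$ for large $R$.

Using a Lipschitz cutoff, write $h_1(c^{-1}g)=h'(g)+h''(g)$. Here $h'$ and $h''$ are test
functions, $\int h''=o(1)$, and $|\Delta_j|_v\geq e^{-H}$ on the support of $h'$. By Lemma
\ref{lem:count}, the contribution of $h''$ is $o(1)$. By Proposition \ref{prop:stable}, it
remains to show that $\Orb_y(h')\leq A\Orb_y(h_2)$ for all $y$.

The element $cu^-su^+$ is conjugate to $s\cdot u^+cu^-$. Expanding the trace of $\wedge^j$ gives,
on the support of $h'$,
\begin{equation}\label{eq:coefficients}
e_j(cu^-su^+)=s^{(j)}\Delta_j\cdot\big(1+O(e^{-\kappa R})\big).
\end{equation}
The same error bound holds for the logarithmic derivatives in $s$. Thus, for fixed $u^\pm$, the
map $s\mapsto(e_1,\dots,e_{d-1})$ is $C^1$-close to a translation of the group
$((K\otimes\mathbb R)^\times)^{d-1}$.

Let $k$ be $d-1$ times the number of archimedean places. The push-forward of $h'$ under
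$(e_1,\dots,e_{d-1})$ has density $O(H^{-k})$ with respect to multiplicative Haar measure. It is
supported in the box $\big|\log|e_j|_v-R\omega_j\big|\leq3H$. Now apply \eqref{eq:coefficients}
with $c=1$, in which case all the $\Delta_j$ are close to $1$. It shows that the push-forward of
$h_2$ has density $O(H^{-k})$ everywhere, and density at least a constant times $H^{-k}$ on this
box.

The polynomials in question have roots of distinct absolute values, so each corresponds to a
single split regular conjugacy class of $G$. By the Weyl integration formula, the density of
the push-forward of $h$ at $f_y$ is
\begin{equation}\label{eq:Weyl}
\big|N_{K/\mathbb Q}\disc f_y\big|\cdot\Orb_y(h),
\end{equation}
up to a factor that is independent of $h$ and is bounded above and below. The required
inequality follows.
\end{proof}

\section{Units in centralizers}\label{sec:units}

\subsection{Conductors}

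Fix a coset $\mathcal C_0=y_0\Gamma[M]$ with the following two properties:
\begin{enumerate}
\item For every $y\in\mathcal C_0$, the Galois group of $f_y$ over $K$ is $S_d$.
\item At the primes where $D$ does not split, the valuation of $\disc f_y$ is constant on
$\mathcal C_0$.
\end{enumerate}
Such a coset exists with $y_0$ in any given finite index subgroup of $\Gamma$. To see this, use
strong approximation to make $f_{y_0}$ have the factorization types $(d)$, $(d-1,1)$ and
$(2,1,\dots,1)$ modulo three auxiliary primes. Then take $M$ sufficiently divisible.

Write $\mu=\mu_{h_2}^{\mathcal C_0}$. We only consider $y\in\mathcal C_0$ whose characteristic
polynomial is that of an element in the support of $h_2$. Then
$|e_j(y)|_v\leq e^{R\omega_j+O(H)}$ for all $j$ and $v$, and the number of polynomials over $O$
in this box is $Y^{\omega+o(1)}$. Also $|N_{K/\mathbb Q}\disc f_y|=Y^{2\omega+o(1)}$.

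The field $L=K(y)$ has degree $d$ over $K$, and every archimedean place of $K$ splits completely
in it. Let $O_L$ be its ring of integers, and let $a_Q(y)$ be the length of
$(O_L/O[y])\otimes O_Q$. Then
\[
\disc f_y\cdot O=\disc(L/K)\prod_QQ^{2a_Q(y)}.
\]
A given field $L$ arises from only $R^{O(1)}$ polynomials. Indeed, $y$ is a unit of logarithmic
height $O(R)$, and the heights of non-torsion units of bounded degree are bounded away from
zero.

\begin{lemma}\label{lem:mass}
For every set $\mathcal F$ of polynomials,
\[
\mu\big(\{y\mid f_y\in\mathcal F\}\big)\leq|\mathcal F|\,Y^{-\omega+o(1)}+O(e^{-\kappa R}).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:Weyl}, $\Orb_y(h_2)\leq Y^{-2\omega+o(1)}$. In view of Proposition
\ref{prop:stable}, it is enough to show that the sum of $\vol(\Gamma[M]_y\backslash G_y)$, over
the classes in $\mathcal C_0$ with a given characteristic polynomial, is at most
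$Y^{\omega+o(1)}$.

By Eichler's adelic count of embeddings, this sum is at most a constant times
$h_L\,\mathrm{Reg}_L\prod_QI_Q$. Here $h_L$ and $\mathrm{Reg}_L$ are the class number and
regulator of $L$. The factor $I_Q$ is the orbital integral at $y$ of the characteristic function
of $(\mathfrak D\otimes O_Q)^\times$, where this group and $(O_L\otimes O_Q)^\times$ are given
volume one.

By Landau's bound, $h_L\mathrm{Reg}_L\leq|\disc(L/K)|^{1/2}Y^{o(1)}$. At the primes where $D$
does not split, $y$ stays in a compact set of regular elements, so $I_Q$ is bounded. At the
other primes, $I_Q=1$ if $a_Q(y)=0$. In general, Yun's bound \cite[Theorem 1.5]{Yun13} gives
$I_Q=O_\epsilon\big(|Q|^{(1+\epsilon)a_Q(y)}\big)$ for every $\epsilon>0$. The whole product is
therefore at most $|N_{K/\mathbb Q}\disc f_y|^{1/2}Y^{o(1)}$.
\end{proof}

\begin{lemma}\label{lem:conductor}
Fix $\kappa_1>0$. There is a stable set of $\mu$-measure $o(1)$ outside of which the following
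hold:
\begin{enumerate}
\item $a_Q(y)=0$ whenever $e^{\kappa_1R}<|Q|\leq Y^{0.99}$.
\item $\sum_{|Q|>Y^{0.99}}a_Q(y)\leq d-3$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:mass}, it is enough to show that each condition fails for at most
$Y^{\omega-\kappa}$ polynomials.
\begin{enumerate}
\item The discriminant is a squarefree polynomial in $e_1,\dots,e_{d-1}$. As a polynomial in
$e_1$ it has degree $d$ and leading coefficient $\pm(d-1)^{d-1}$. Its discriminant with respect
to $e_1$ is therefore a non-zero polynomial $\delta(e_2,\dots,e_{d-1})$, which vanishes on a
proportion $O(e^{-\kappa R})$ of our box.

Fix $e_2,\dots,e_{d-1}$ with $\delta\neq0$. The coefficient $e_1$ ranges over the points of $O$
in a cube of volume $V=Y^{1+o(1)}$. If $Q\nmid\delta$, the condition $Q^2\mid\disc f$ confines
$e_1$ to at most $d$ classes modulo $Q^2$, which contain $O(V/|Q|^2+1)$ points of the cube. For
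each of the $O(R)$ primes that divide $\delta$, it confines $e_1$ to at most $d$ classes modulo
$Q$, which contain $O(V/|Q|+1)$ points. Summing over the given range of $Q$, we get
$O(RVe^{-\kappa_1R}+Y^{0.99})$ points.

\item If the second condition fails, then
\[
|\disc(L/K)|\leq Y^{2\omega-1.98(d-2)+o(1)}\leq Y^{3.98-0.98d+o(1)}.
\]
This is impossible for $d\geq5$. By a theorem of Schmidt \cite{Sch95}, the number of extensions
of $K$ of degree $d$ whose discriminant has norm at most $B$ is $O(B^{(d+2)/4})$. So there are
at most $Y^{1.3+o(1)}$ possible fields if $d=3$, and at most $Y^{0.09+o(1)}$ if $d=4$. Each
gives $R^{O(1)}$ polynomials, and $\omega\geq1.5$.\qedhere
\end{enumerate}
\end{proof}

\begin{definition}
Given $W$ and $\kappa_1$, we say that $y$ is {\bf tame} if it satisfies the two conditions of
Lemma \ref{lem:conductor}, and $a_Q(y)=0$ whenever $W<|Q|\leq e^{\kappa_1R}$.
\end{definition}

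From now on, $\ell$ is a fixed prime number with $\ell>W^d$ and $\ell>d$, and $\ell$ is
unramified in $K$. In particular, $K$ does not contain a primitive $\ell$th root of unity
$\zeta_\ell$.

\begin{lemma}\label{lem:unit}
If $R$ is large and $y$ is tame, then there is $z\in O[y]\cap\Gamma$ such that
$z\notin\langle y\rangle(L^\times)^\ell$.
\end{lemma}

\begin{proof}
Let $E$ be the group of units of $O_L$ whose norm to $K$ is $1$, and let $E'=E\cap O[y]$. By
Dirichlet's theorem, $E$ has rank at least $d-1$. Since $\zeta_\ell\notin K$, the group
$E/E^\ell$ embeds in $L^\times/(L^\times)^\ell$.

The group $E/E'$ embeds in the product of the finite groups
\[
B_Q=(O_L\otimes O_Q)^\times/O_Q[y]^\times.
\]
If $|Q|\leq W$, the order of $B_Q$ is prime to $\ell$, because $\ell>W^d$. If
$W<|Q|\leq Y^{0.99}$, then $B_Q$ is trivial.

Suppose that $|Q|>Y^{0.99}$. Then $Q\nmid\ell$, so the $\ell$-part of $B_Q$ can be computed on
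residue fields. Let $k$ be a residue field of $O_Q[y]$, and let $k_1,\dots,k_t$ be the residue
fields of $O_L\otimes O_Q$ above it. The group $(\prod k_i^\times)/k^\times$ is generated by $t$
elements, and by $t-1$ elements if some $k_i$ equals $k$. In either case it is generated by
$\sum_i[k_i:k]-1$ elements. The sum of these numbers over all $k$ is at most $a_Q(y)$.

Hence the $\ell$-part of $E/E'$ is generated by $d-3$ elements. The image of $E'$ in $E/E^\ell$
thus has dimension at least $2$, so it is not spanned by $y$.
\end{proof}

\subsection{The large sieve}

For every tame polynomial $f_y$, fix $z$ as in Lemma \ref{lem:unit}. Let $\widetilde L$ be the
splitting field of $f_y$. Let $y_1,\dots,y_d\in\widetilde L$ be its roots, and let
$z_1,\dots,z_d$ be the corresponding conjugates of $z$. Put
\[
K_y=\widetilde L\big(\zeta_\ell,y_1^{1/\ell},\dots,y_d^{1/\ell}\big),\qquad
K'_y=K_y\big((z_i/z_j)^{1/\ell}\mid i\neq j\big).
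\]
Both fields are Galois over $K$, have degree bounded in terms of $d$ and $\ell$, and are
unramified outside $\ell\disc f_y$. Their discriminants therefore have norm $e^{O(R)}$,
whatever the size of $z$.

Let $\psi_y$ be the Kummer character of $K_y$ attached to $z_1/z_2$, and define a
representation of $\Gal(K_y'/K)$ by
\[
\tau_y=\bigoplus_{i=1}^{\ell-1}\Ind_{K_y}^K\psi_y^i .
\]
Its character is real.

\begin{lemma}\label{lem:Kummer}
The character $\psi_y$ has order $\ell$. If $\tau_y$ and $\tau_{y'}$ have a common irreducible
constituent, then $K'_y$ contains the splitting field of $f_{y'}$.
\end{lemma}

\begin{proof}
Let $\mathfrak A$ be the root lattice of type $A_{d-1}$ modulo $\ell$. Since $\ell>d$, it is an
absolutely irreducible $S_d$-module. The ratios $y_i/y_j$ and $z_i/z_j$ define equivariant maps
$\iota_y,\iota_z:\mathfrak A\to\widetilde L^\times/(\widetilde L^\times)^\ell$. As
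$\prod y_i=1$, the image of $\iota_y$ contains the classes of the $y_i$.

Suppose that $\psi_y$ is trivial. The degree of $\widetilde L(\zeta_\ell)/\widetilde L$ is prime
to $\ell$, so Kummer theory shows that the image of $\iota_z$ is contained in the image of
$\iota_y$. By Schur's lemma, $\iota_z=t\iota_y$ for some integer $t$. Put $x=zy^{-t}$. Then
$x_1^d=\prod_j(x_1/x_j)$ is an $\ell$th power in $\widetilde L$. Since $\ell$ is prime to $d!$,
the element $x$ is an $\ell$th power in $L$. This contradicts the choice of $z$.

It follows that $\mathfrak V=\Gal(K_y'/K_y)$ is the dual of $\mathfrak A$, twisted by the
cyclotomic character. In particular, it is a minimal normal subgroup of $\Gal(K'_y/K)$. An
irreducible constituent of $\tau_y$ is non-trivial on $\mathfrak V$, so its kernel meets
$\mathfrak V$ trivially and centralizes it. Hence the kernel acts on $\mathfrak A$ by scalars.
As $d\geq3$, its image in $S_d$ is trivial. The field cut out by the constituent therefore
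contains $\widetilde L$. Applying this to $y'$ gives the second claim.
\end{proof}

Let $t_y(P)$ be the trace of a Frobenius element at $P$ in $\tau_y$. We set $t_y(P)=0$ if
$P\mid\ell\disc f_y$, or if $|P|$ is smaller than a large constant depending on $d$ and $\ell$.
Extend $t_y$ completely multiplicatively to all ideals of $O$.

\begin{lemma}\label{lem:sieve}
Fix $\eta>0$, and let $R=(\log X)^4$. Let $\mathcal P$ be a set of at least $X/(\log X)^2$
primes with norms in $(X,2X]$. The set of tame $y$ such that
\begin{equation}\label{eq:exceptional}
\Big|\sum_{P\in\mathcal P}t_y(P)\Big|\geq\eta|\mathcal P|
\end{equation}
has $\mu$-measure $o(1)$.
\end{lemma}

\begin{proof}
Choose a maximal family $\mathcal Y$ of tame polynomials that satisfy \eqref{eq:exceptional} and
whose representations $\tau_y$ have pairwise no common constituent. We will show that
$|\mathcal Y|=e^{o(R)}$. This is enough. Indeed, by Lemma \ref{lem:Kummer}, every tame $y$ that
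satisfies \eqref{eq:exceptional} then generates one of $e^{o(R)}$ fields. These give $e^{o(R)}$
polynomials, and Lemma \ref{lem:mass} applies.

Let $y,y'$ be distinct members of $\mathcal Y$. By Mackey's formula, $\tau_y\otimes\tau_{y'}$ is
a sum of representations induced from characters. It has no invariant vector, so these
characters are non-trivial. Its Artin $L$-function is thus a product of entire Hecke
$L$-functions of bounded degree and of conductor $e^{O(R)}$. On $\operatorname{Re}s\geq3/4$, the
series $\sum t_y(I)t_{y'}(I)|I|^{-s}$ differs from this $L$-function by a holomorphic Euler
product of size $e^{O(R)}$.

Fix a smooth, non-negative, compactly supported function $\varphi$ with $\varphi\geq1$ on
$[0,1]$. Mellin inversion and the convexity bound \cite[Chapter 5]{IK04} give
\[
\sum_I\varphi(|I|/B)\,t_y(I)t_{y'}(I)=O\big(B^{3/4}e^{O(R)}\big).
\]
For $y=y'$, the same sum is at most $B(\log B)^{O(1)}$. Since $|\mathcal Y|\leq e^{O(R)}$, there
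is a constant $A_1$ such that the off-diagonal terms are negligible when $B\geq e^{A_1R}$. For
such $B$, duality yields
\[
\sum_{y\in\mathcal Y}\Big|\sum_{|I|\leq B}b_I\,t_y(I)\Big|^2\leq B(\log B)^{O(1)}\sum_I|b_I|^2
\]
for all coefficients $b_I$.

Take $j=\lceil A_1R/\log X\rceil=O(R^{3/4})$ and $B=(2X)^j$. Define $b_I$ by expanding
$\big(\sum_{P\in\mathcal P}t_y(P)\big)^j$. Then $\sum|b_I|^2\leq j!\,|\mathcal P|^j$, and so
\[
|\mathcal Y|\leq R^{O(1)}\Big(\frac{2Xj}{\eta^2|\mathcal P|}\Big)^j
\leq\exp\big(O(R^{3/4}\log R)\big).\qedhere
\]
\end{proof}

\subsection{Most elements are good}

\begin{proposition}\label{prop:good}
Let $\epsilon>0$ and $m\geq1$. For every sufficiently large prime number $\ell$, the following
holds for all sufficiently large $X$, with $R=(\log X)^4$.

Let $\mathcal P$ be a set of at least $X/(\log X)^2$ primes, whose norms lie in $(X,2X]$ and are
congruent to $1$ modulo $\ell$. Then there are $P\in\mathcal P$ and a coset
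$\mathcal C\subseteq\mathcal C_0$ of $\Gamma[MP^m]$, consisting of $P$-admissible elements, such
that
\[
\mu_{h_2}^{\mathcal C}\big(\{y\in\mathcal C\mid y\text{ is not $P$-good}\}\big)\leq\epsilon.
\]
\end{proposition}

\begin{proof}
We choose $\kappa_1$ small, then $W>|M|$ large in terms of $\epsilon$, and then $\ell$. Let
$\mathcal A_P$ be the set of $P$-admissible elements of $\mathcal C_0$, and let
$\mathcal B_P\subseteq\mathcal A_P$ be the set of those that are not $P$-good. By Lemma
\ref{lem:count}, $\mu(\mathcal A_P)$ equals, up to $o(1)$, the proportion of admissible elements
in $\SL_d(k_P)$. So it is bounded below by a positive constant depending only on $d$ and $\ell$.

We first bound the contribution of elements that are not tame. The discriminant is a squarefree
function on $\SL_d$. Hence it vanishes on a proportion $O(|Q|^{-2})$ of $\SL_d(O/Q^2)$. An
element of $\mathcal A_P$ has $a_P(y)=0$. For every other prime $Q$ with
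$W<|Q|\leq e^{\kappa_1R}$, apply Lemma \ref{lem:count} at level $MPQ^2$. If $\kappa_1$ is small,
the sum of the error terms is $o(1)$. Together with Lemma \ref{lem:conductor}, this gives
\begin{equation}\label{eq:wild}
\mu\big(\{y\in\mathcal A_P\mid y\text{ is not tame}\}\big)\leq O(1/W)\,\mu(\mathcal A_P)+o(1),
\end{equation}
where the constant in $O(1/W)$ does not depend on $\ell$.

Now let $y$ be tame and let $P\in\mathcal P$. If $y\notin\mathcal A_P$, then either
$P\mid\disc f_y$ or $P$ does not split completely in $K_y$. In both cases $t_y(P)=0$. If
$y\in\mathcal A_P$, then $P$ splits completely in $K_y$, and
\[
\frac{t_y(P)}{[K_y:K]}=\ell\,\theta-1,
\]
where $\theta$ is the proportion of primes of $K_y$ above $P$ at which $z_1/z_2$ is an $\ell$th
power. If $y\in\mathcal B_P$, then two eigenvalues of $z$ modulo $P$ have a ratio that is an
$\ell$th power. Since the Galois group permutes the pairs of roots transitively,
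$\theta\geq1/d^2$ in this case. Therefore, if $y$ does not satisfy \eqref{eq:exceptional}, then
\[
\#\{P\in\mathcal P\mid y\in\mathcal B_P\}\leq\frac{d^2}{\ell}
\Big(\#\{P\in\mathcal P\mid y\in\mathcal A_P\}+\eta|\mathcal P|\Big).
\]

Integrate this with respect to $\mu$, and use \eqref{eq:wild} and Lemma \ref{lem:sieve}. We
obtain
\[
\avg_P\mu(\mathcal B_P)\leq\Big(\frac{d^2}{\ell}+O(1/W)\Big)\avg_P\mu(\mathcal A_P)
+\frac{d^2\eta}{\ell}+o(1).
\]
If $W$ and $\ell$ are large and $\eta$ is small, it follows that
$\mu(\mathcal B_P)\leq\frac\epsilon2\mu(\mathcal A_P)$ for some $P\in\mathcal P$. The set
$\mathcal A_P$ is a union of cosets of $\Gamma[MP^m]$, and one of them satisfies the same
inequality. The total $\mu_{h_2}^{\mathcal C}$-measure of such a coset $\mathcal C$ is $1+o(1)$,
by Lemma \ref{lem:count}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Suppose that $C_0\neq1$, and let $F$, $\Gamma_0$ and $m$ be as in \S\ref{sec:kernel}. Choose the
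coset $\mathcal C_0=y_0\Gamma[M]$ of \S\ref{sec:units} with $y_0\in\Gamma_0$. Let $A$ be the
constant of Proposition \ref{prop:domination}, and put
\[
\epsilon=\frac{1}{2A\,|F|\,[\Gamma:\Gamma_0]}.
\]
Fix a prime number $\ell$ large enough for Propositions \ref{prop:patterns} and
\ref{prop:good}.

By Proposition \ref{prop:free}, there are arbitrarily large $X$ for which Proposition
\ref{prop:good} can be applied to a set of free primes. Put $R=(\log X)^4$. We get a free prime
$P$ with $X<|P|\leq2X$, and a coset $\mathcal C\subseteq\mathcal C_0$ of
$\Lambda=\Gamma[MP^m]$. The elements of $\mathcal C$ have a common $P$-admissible reduction
$\bar y$ modulo $P^m$. The set $\mathcal N$ of elements of $\mathcal C$ that are not $P$-good is
stable, and $\mu_{h_2}^{\mathcal C}(\mathcal N)\leq\epsilon$.

Let $\mathcal S\subseteq\Gamma_0\cap\Lambda$ be the set given by Proposition
\ref{prop:patterns}. We have $\log|MP^m|=O(R^{1/4})$, and $\log\|c\|=O(R^{3/4})$ for every
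$c\in\mathcal S$. Thus Proposition \ref{prop:domination} applies, and
\begin{equation}\label{eq:final}
\mu_{h_1}^{\mathcal C}\big(\{w\in\mathcal C\mid cw\in\mathcal N\text{ for some }
c\in\mathcal S\}\big)\leq|F|A\epsilon+o(1)=\frac1{2[\Gamma:\Gamma_0]}+o(1).
\end{equation}
By Proposition \ref{prop:patterns}, the set on the left contains $\mathcal C\cap\Gamma_0$.

On the other hand, $\mathcal C\cap\Gamma_0$ is not empty, because $y_0\in\Gamma_0$ and the
closure of $\Gamma_0\cap\Gamma[M]$ in $\oG$ contains $\SL_d(O_P)$. It is therefore a coset of
$\Lambda\cap\Gamma_0$. By Lemma \ref{lem:count},
\[
\mu_{h_1}^{\mathcal C}(\mathcal C\cap\Gamma_0)=\frac1{[\Lambda:\Lambda\cap\Gamma_0]}+o(1)
\geq\frac1{[\Gamma:\Gamma_0]}+o(1).
\]
For large $X$ this contradicts \eqref{eq:final}. Hence $C_0=1$, and the theorem follows from
(A). \qed

\end{document}
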